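\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\p}{\partial}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\title{Global stability for quasilinear wave equations satisfying the null condition with non-localized data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove global stability for systems of quasilinear wave equations in $\R^{3+1}$ satisfying the null condition when the data are small in the unweighted space $W^{N,3/2}$. The result holds more generally in a translation invariant Morrey space, which contains data of infinite energy that do not decay at infinity. The semilinear null forms may have variable coefficients, and for this class of equations the exponent $3/2$ is sharp. We commute only with translations. The proof combines flux estimates on auxiliary light cones with an energy estimate along the flow lines of the energy current.
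\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns small solutions of wave equations satisfying the \emph{null condition} whose data are not concentrated around any point. The basic example is a symmetric system
\begin{equation}\label{eq:intro}
\Box\phi^I=G^{I\alpha\beta\gamma}_{JK}\,\p_\gamma\phi^K\,\p_\alpha\p_\beta\phi^J+B^{I\alpha\beta}_{JK}\,\p_\alpha\phi^J\p_\beta\phi^K
\end{equation}
in $\R^{3+1}$, where $G$ and $B$ are null forms. The theorem of Christodoulou and Klainerman gives global solutions when the data are small in a Sobolev norm with weights in $|x|$. We ask whether the weights can be removed, so that the hypothesis is as translation invariant as the equation. Informally, our answer is

\begin{theorem}\label{thm:rough}
Let $1\le q\le 3/2$. Data for \eqref{eq:intro} which are small in $L^q(\R^3)$, along with sufficiently many derivatives, give rise to global solutions whose derivatives decay uniformly as $t\to\infty$. This remains true when $B$ depends on $(t,x)$ and has bounded derivatives. If such coefficients and higher order terms are allowed, the statement is false for every $q>3/2$.
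\end{theorem}

The precise statements are Theorems~\ref{thm:main} and \ref{thm:sharp} in Section~\ref{sec:thm}. The first of them allows for higher order terms and for a larger class of data. This class contains, for instance, infinitely many sparsely placed bumps of equal size.

Section~\ref{sec:background} discusses earlier work, Section~\ref{sec:difficulties} explains what is lost along with the weights, and Section~\ref{sec:overview} describes the argument and the layout of the paper.

\subsection{Background and previous results}\label{sec:background}

The first general global existence theorems for nonlinear wave equations did not use weights. Klainerman \cite{Kl80}, Shatah \cite{Sh}, and Klainerman--Ponce \cite{KP} combined energy estimates with dispersive estimates for data in $L^q$ based Sobolev spaces. For quadratic nonlinearities, this approach requires high dimensions. In three dimensions, John \cite{Jo} showed that small solutions can blow up. Christodoulou \cite{Ch} and Klainerman \cite{Kl86} proved that the null condition prevents this, by conformal compactification and by commuting with the Lorentz and scaling vector fields, respectively. Both methods choose an origin and require the data to decay away from it.

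Much subsequent work has reduced this requirement. We mention the proof by spacetime resonances of Pusateri--Shatah \cite{PS}, the lower weights of Hidano--Yokoyama \cite{HY}, and the proof of Facci--Metcalfe \cite{FM}, which builds on the $r^p$ method of Dafermos--Rodnianski \cite{DR}. Very recently, Zhang--Zhou \cite{ZZ} gave a proof which uses no decay in time and assumes instead that angular derivatives of the data are small. All of these hypotheses still refer to an origin. Weakly decaying data have also been studied for cubic systems \cite{GLY} and for irrotational Chaplygin gases \cite{GY}, and unweighted results are classical for special semilinear equations such as wave maps \cite{Ta}.

The closest result to ours is due to Anderson--Pasqualotto \cite{AP}. They treat data localized around a finite collection of points, with a smallness condition that is independent of the scale of the configuration, and they deduce global existence for some data of large finite energy. Here the data need not be localized around any collection of points, and when they are, the collection may be infinite. To our knowledge, global stability for general quasilinear systems satisfying the null condition was not previously known in $W^{N,q}$ for any $q$, including $q=1$.

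Our method starts from the work of Anderson--Zbarsky \cite{AZ}, which extends \cite{An}. They consider data supported in the unit ball, but their null forms have variable coefficients, which rules out weighted commutators. Their idea is to recover pointwise bounds, including improved bounds for good derivatives, by pairing the solution with an auxiliary wave sent backwards from the point of interest. The resulting integrals are controlled by expanding the null form in the frame of the auxiliary cone, using the energy flux through that cone, and computing how different cones intersect. None of these steps needs an origin, and we use all of them. The argument in \cite{AZ} is then closed with $r^p$ estimates, which do need one and which we must replace.

Several other ideas in the proof have precedents. Combining the fundamental solution with fluxes through cones goes back to Eardley--Moncrief \cite{EM}. Spacetime estimates for null forms originate with Klainerman--Machedon \cite{KM}, and physical space proofs appear in \cite{KRT}. Our energy estimate may be viewed as a Lagrangian form of Alinhac's ghost weight \cite{Al}. Our estimate along curves is related to the reversed Strichartz estimates of Beceanu--Goldberg \cite{BG}, which control time integrals of a wave at a fixed point. The norm on the data is the large scale part of the Fefferman--Phong norm \cite{Fe}.

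\subsection{Main difficulties}\label{sec:difficulties}

The first difficulty is slow decay. Data of size $T^{-4/3}$ on a shell of radius $T$ and unit width have size one in $L^{3/2}$, and they can focus to amplitude $T^{-1/3}$ at time $T$. This rate is far from integrable, so the null condition must be used even in the top order energy estimate.

The second difficulty is that there is no preferred family of light cones. Waves arrive at a given point from all directions, and no derivative is good for all of them. We could write the solution as a superposition of spherical waves and use a ghost weight for each, but summing the resulting estimates requires data in $L^1$.

Finally, even $L^1$ is not preserved by the nonlinearity. The null form of two spherical waves can have spacetime $L^1$ norm of size one on every dyadic time interval.

\subsection{Proof overview}\label{sec:overview}

We view the energy as a fluid which moves with the velocity of the energy current. Its flow lines are causal curves, up to a quasilinear error. The null condition implies that the energy carried by a flow line grows at a rate controlled by those derivatives of $\phi$ which are good \emph{for that curve}.

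We estimate these derivatives with an auxiliary multiplier based at each point of the curve. This expresses them as a superposition of spherical waves, each weighted by the square root of the rate at which the curve crosses its front. A causal curve crosses each front only once, and the geometry of intersecting cones shows that few fronts are crossed slowly. The resulting kernel lies in $L^3$, which is the origin of the exponent $3/2$.

To apply this to the nonlinear solution, we show that the null form of two waves with $L^{3/2}$ data lies in $L^1_tL^{3/2}_x$ and gains a power of time. Flux and energy estimates give this bound with no gain. The gain comes from a dichotomy. Where few fronts overlap, the $L^2$ estimate improves. The set where many fronts overlap is thin, and there the $L^1$ estimate improves. This gain pays for the derivatives lost in the pointwise estimates.

Sections~\ref{sec:notation} and \ref{sec:thm} contain the notation and the results, and Section~\ref{sec:null} treats the algebra of null forms. Auxiliary multipliers are used in Section~\ref{sec:aux}, and the geometry is studied in Section~\ref{sec:geometry}. Section~\ref{sec:linear} combines these into estimates for the linear wave equation. The two Theorems are proved in Sections~\ref{sec:proof} and \ref{sec:sharp}.

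\section{Notation and parameters}\label{sec:notation}

We set $m^{\alpha\beta}=\mathrm{diag}(1,-1,-1,-1)$ and $\Box=\p_t^2-\Delta$. The spatial gradient is $\nabla$, and $\p=(\p_t,\nabla)$. We write $\nabla^{\le j}f$ for the collection of spatial derivatives of order at most $j$, and $\langle t\rangle=1+t$. A \emph{free wave} is a solution of $\Box u=0$.

The letters $R,T,M,\rho$ denote dyadic numbers $1,2,4,\dots$. The intervals
\[
I_R=[R-1,2R-1)
\]
partition $[0,\infty)$. A \emph{cube} has sides parallel to the axes, dyadic side length, and an arbitrary center. The concentric dilate of $K$ by a factor $a$ is $aK$.

For a covector $P=(P_0,P')$ and a velocity $W\in\R^3$ with $|W|\le1$, we define the seminorm
\[
|P|_W^2=|P|^2+2P_0\,W\cdot P'=|P'+P_0W|^2+(1-|W|^2)P_0^2 .
\]
We think of $|\p u|_W$ as the size of the good derivatives for an observer with velocity $W$. For $\omega\in S^2$, let $\xi_\omega=(1,-\omega)$. Then
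\begin{equation}\label{eq:seminorm}
|P|_\omega=|P-P_0\xi_\omega|,\qquad |\xi_\omega|_W^2=2(1-W\cdot\omega),\qquad (1-|W|)|P|^2\le|P|_W^2\le2|P|^2 .
\end{equation}
The classical null forms are $Q_0(P,\tilde P)=m^{\alpha\beta}P_\alpha\tilde P_\beta$ and $Q_{\alpha\beta}(P,\tilde P)=P_\alpha\tilde P_\beta-P_\beta\tilde P_\alpha$. We denote by $\Q(P,\tilde P)$ the sum of their absolute values. For vector valued functions, $|\cdot|_W^2$ and $\Q$ are summed over components.

The thickened backward cone from $(t,x)$ meets $\{t=0\}$ in the shell $S(t,x)$, and a wave from $y$ arrives at $x$ in the direction $\omega(x,y)$, where
\[
S(t,x)=\{y:\ |t-|x-y||\le1\},\qquad \omega(x,y)=\frac{x-y}{|x-y|}.
\]
The shell $S^*(t,x)$ is defined in the same way with $2$ in place of $1$.

Finally, we fix the parameters
\[
\delta=\frac1{200},\qquad \eta=\frac{\delta}{10},\qquad p=\frac3{2+\eta},\qquad k=50000,\qquad N=2k,
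\]
which we have not tried to optimize. Thus $p$ is slightly smaller than $3/2$, and its dual exponent $p'=3/(1-\eta)$ lies in $(3,4)$. Constants may depend on these parameters and on the equation, but not on the size $\epsilon$ of the data.

\section{Main Theorems}\label{sec:thm}

We consider the following system for $\phi$ with values in $\R^d$:
\begin{equation}\label{eq:main}
\Box\phi=h^{\alpha\beta}(\p\phi)\,\p_\alpha\p_\beta\phi+B(t,x,\p\phi),\qquad (\phi,\p_t\phi)|_{t=0}=(\phi_0,\phi_1).
\end{equation}

\begin{definition}
The system \eqref{eq:main} is \emph{admissible} if $h$ and $B$ are smooth and the following hold.
\begin{enumerate}
\item The $h^{\alpha\beta}=h^{\beta\alpha}$ are symmetric $d\times d$ matrices with $h^{\alpha\beta}(P)=G^{\alpha\beta\gamma}_AP^A_\gamma+O(|P|^2)$.
\item Every derivative of $B$ is bounded on $\{|P|\le1\}$, and $B(t,x,P)=B^{\alpha\beta}_{AA'}(t,x)P^A_\alpha P^{A'}_\beta+O(|P|^3)$.
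\item For all $A,A'$ and all null $\xi$, we have $G_A^{\alpha\beta\gamma}\xi_\alpha\xi_\beta\xi_\gamma=0$ and $B_{AA'}^{\alpha\beta}(t,x)\xi_\alpha\xi_\beta=0$.
\end{enumerate}
\end{definition}

When $B$ is independent of $(t,x)$, this is the classical null condition.

\begin{theorem}\label{thm:main}
For each admissible system, there are $\epsilon_0,C>0$ with the following property. Let $\epsilon\le\epsilon_0$, and let $(\phi_0,\phi_1)$ be smooth data such that
\begin{equation}\label{eq:data}
\|(\nabla\phi_0,\phi_1)\|_{W^{N+1,p}(K)}\le\epsilon\rho^{\eta}\qquad\text{for every $\rho$ and every cube $K$ of side $\rho$.}
\end{equation}
Then \eqref{eq:main} has a unique smooth solution on $[0,\infty)\times\R^3$. It satisfies
\begin{equation}\label{eq:decay}
|\nabla^{\le k+1}\p\phi(t,x)|\le C\epsilon\langle t\rangle^{-1/3+\eta}.
\end{equation}
Moreover, if $E\subset\R^3$ is open and $E_{2t}$ is its $2t$-neighborhood, then
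\begin{equation}\label{eq:energy}
\|\nabla^{\le N}\p\phi(t)\|_{L^2(E)}\le C\langle t\rangle^{C\epsilon}\|\nabla^{\le N}\p\phi(0)\|_{L^2(E_{2t})}.
\end{equation}
\end{theorem}

Let $D=|\nabla^{\le N+1}(\nabla\phi_0,\phi_1)|$. Up to a constant factor, each of the following implies \eqref{eq:data}.
\begin{enumerate}
\item The norm of $D$ in $L^{3/2}$, or only in weak $L^{3/2}$, is at most $\epsilon$. This follows from H\"older's inequality, because $|K|^{1/p-2/3}=\rho^\eta$. By Sobolev embedding, it includes the case $\|(\nabla\phi_0,\phi_1)\|_{W^{N+2,q}}\le\epsilon$ with $1\le q\le3/2$.
\item We have $D\le\epsilon\sum_jc_j(1+|x-x_j|)^{-2}$ with $c_j\ge0$, $\sum_jc_j\le1$, and arbitrary points $x_j$. This follows from the previous case and the triangle inequality.
\item We have $D\le\epsilon$, the data are supported in unit balls around points $x_j$, and each cube of side $\rho$ contains at most $\rho^\eta$ of these points. There may be infinitely many points, so such data need not decay or have finite energy.
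\end{enumerate}

The exponent $3/2$ cannot be increased.

\begin{theorem}\label{thm:sharp}
Consider the admissible system
\begin{equation}\label{eq:counter}
\Box\phi=0,\qquad \Box\psi=2\cos(t)\,Q_0(\p\phi,\p\psi),\qquad \Box\zeta=|\p\zeta|^4+|\p\psi|^4,
\end{equation}
where $\phi,\zeta$ are real and $\psi$ is complex. For every $q>3/2$ and every $n$, there are smooth compactly supported data, arbitrarily small in $W^{n,q}$, for which there is no global smooth solution.
\end{theorem}

This example has a time periodic coefficient, and we make no claim about optimality among equations with constant coefficients. We also note that, unlike in \cite{AZ}, the quasilinear coefficients $G$ are taken to be constant. The energy estimate would otherwise contain $\p_\alpha G^{\alpha\beta\gamma}$, which need not be a null form.

\section{Properties of the null forms}\label{sec:null}

We first record some algebraic facts. Below, $Q$ stands for any of the classical null forms.

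\begin{lemma}\label{lem:null}
\begin{enumerate}
\item For $|W|\le1$, we have $\Q(P,\tilde P)\lesssim|P|_W|\tilde P|+|P||\tilde P|_W$. In particular, $\Q(\xi_\omega,P)\lesssim|P|_\omega$.
\item Suppose that $c^{\alpha\beta\gamma}\xi_\alpha\xi_\beta\xi_\gamma=0$ for all null $\xi$. Then $c^{\alpha\beta\gamma}\p_\gamma u\,\p_\alpha\p_\beta v$ is a linear combination of the terms $\p_\gamma u\,\Box v$ and $Q(\p u,\p\p_jv)$ with $j=1,2,3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W=|W|\omega$. Then $|P|_W^2=(1-|W|)|P|^2+|W||P|_\omega^2\ge\frac12|P|_\omega^2$. The first claim follows by expanding $P$ and $\tilde P$ around $P_0\xi_\omega$ and $\tilde P_0\xi_\omega$, since $Q(\xi_\omega,\xi_\omega)=0$.

For the second claim, we may symmetrize $c$ at the cost of terms $Q_{\alpha\beta}(\p u,\p\p_\mu v)$. A cubic polynomial vanishing on the null cone is $m(\xi,\xi)$ times a linear form. The symmetric part therefore gives terms $\p_\gamma u\Box v$ and $Q_0(\p u,\p\p_\mu v)$. The terms with $\mu=0$ are removed by the following identities, in which repeated indices are summed:
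\begin{align*}
Q_0(\p u,\p\p_tv)&=Q_{0j}(\p u,\p\p_jv)+\p_tu\,\Box v,\\
Q_{0i}(\p u,\p\p_tv)&=Q_0(\p u,\p\p_iv)+Q_{ji}(\p u,\p\p_jv)-\p_iu\,\Box v,\\
Q_{ij}(\p u,\p\p_tv)&=Q_{0j}(\p u,\p\p_iv)-Q_{0i}(\p u,\p\p_jv).\qedhere
\end{align*}
\end{proof}

Given a solution of \eqref{eq:main}, we group its low and high order derivatives by setting
\begin{equation}\label{eq:PhiPsi}
\Phi=\nabla^{\le k+1}\phi,\qquad\Psi=\nabla^{\le N}\phi,\qquad F=\Box\phi .
\end{equation}

\begin{lemma}\label{lem:commuted}
Wherever $|\p\Phi|$ is sufficiently small, we have
\begin{align}
|\nabla^{\le k}F|&\lesssim\Q(\p\Phi,\p\Phi)+|\p\Phi|^3,\label{eq:Flow}\\
|\nabla^{\le N-1}F|&\lesssim|\p\Phi||\p\Psi|,\label{eq:Fhigh}\\
|\Box\Psi-h^{\alpha\beta}\p_\alpha\p_\beta\Psi|&\lesssim\Q(\p\Phi,\p\Psi)+|\p\Phi|^2|\p\Psi|.\label{eq:top}
\end{align}
\end{lemma}

\begin{proof}
We substitute $\p_t^2\phi=\Delta\phi+F$ in \eqref{eq:main} and invert $1-h^{00}$. This writes $F$ as a smooth function of $(t,x,\p\phi,\nabla\p\phi)$ vanishing to second order in the last two arguments. Every bilinear null form is a combination of the classical ones. Together with Lemma~\ref{lem:null}, this shows that the quadratic part of $F$ is a combination of terms $Q(\p\phi,\p\nabla^{\le1}\phi)$, with coefficients whose derivatives are all bounded. This gives \eqref{eq:Flow}.

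After the same substitution, the expressions in \eqref{eq:Fhigh} and \eqref{eq:top} are sums of products of two or more factors $\p\nabla^{a_i}\phi$, with bounded coefficients. Here $|a_i|\le N$ and $\sum|a_i|\le N+1$, so at most one factor has $|a_i|>k$. The quadratic terms in \eqref{eq:top} are again classical null forms by Lemma~\ref{lem:null}. Both bounds follow.
\end{proof}

\section{Pointwise estimates using auxiliary multipliers}\label{sec:aux}

We take the auxiliary multiplier to be the backward wave generated by a point mass at $(t,x)$. Pairing a free wave with it gives Kirchhoff's formula. As in \cite{AZ}, derivatives tangent to the auxiliary cone can be moved onto the multiplier, where they gain a power of $t$. We keep track of this gain separately for each direction.

\begin{proposition}\label{prop:pointwise}
Let $u$ be a free wave, and let $g=|\nabla^{\le4}\p u(0)|$. Let $[\,\cdot\,]$ be a seminorm on covectors with $[P]\le A|P|$. Then, for $t\ge0$,
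\[
[\p u(t,x)]\lesssim\frac1{\langle t\rangle}\int_{S(t,x)}\Big([\xi_{\omega(x,y)}]+\frac A{\langle t\rangle}\Big)g(y)\,dy .
\]
\end{proposition}

\begin{proof}
Let $U=\p u$. Kirchhoff's formula reads
\[
U_\alpha(t,x)=\frac1{4\pi}\int_{S^2}\big(U_\alpha+t(\p_t-\omega\cdot\nabla)U_\alpha\big)(0,x-t\omega)\,d\omega .
\]
We have $(\p_t-\omega\cdot\nabla)U_0=\p_iU_i-\omega_i\p_iU_0$ and $(\p_t-\omega\cdot\nabla)U_j=\p_jU_0-\omega_i\p_jU_i$. We split each $\p_j$ into $\omega_j\,\omega\cdot\nabla$ and a derivative tangent to the sphere. The radial parts add up to $a\,\xi_\omega$, where $a=\omega_i(\omega\cdot\nabla)U_i-(\omega\cdot\nabla)U_0$. A tangential derivative multiplied by $t$ is a derivative in $\omega$, and we integrate it by parts on $S^2$. This gives
\[
[\p u(t,x)]\lesssim\int_{S^2}\big(t[\xi_\omega]+A\big)\,|\nabla^{\le1}U|(0,x-t\omega)\,d\omega .
\]
The embedding $W^{3,1}\subset L^\infty$ gives $|\nabla^{\le1}U|(0,z)\lesssim\int_{|y-z|\le1}g\,dy$. For fixed $y$, the set of $\omega$ with $|x-t\omega-y|\le1$ is empty unless $y\in S(t,x)$, and it lies in a cap of radius $C/\langle t\rangle$ around $\omega(x,y)$. The result follows from Fubini's theorem.
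\end{proof}

We shall also use the energy flux through cones with arbitrary vertices.

\begin{lemma}\label{lem:flux}
For every free wave $v$ of finite energy and every $(s,y)$,
\[
\iint_{|t-s-|x-y||\le1}|\p v|_{\omega(x,y)}^2\,dx\,dt\le2\|\p v\|_{L^\infty L^2}^2 .
\]
\end{lemma}

\begin{proof}
Let $H(w)=\max(-1,\min(w,1))$. Since $\p_t|\p v|^2=2\nabla\cdot(\p_tv\nabla v)$, we have
\[
\frac d{dt}\int H(t-s-|x-y|)\,|\p v|^2\,dx=\int H'(t-s-|x-y|)\,|\p v|^2_{\omega(x,y)}\,dx,
\]
which we integrate in $t$.
\end{proof}

\section{Geometric estimates on cones}\label{sec:geometry}

We begin with the intersection of two auxiliary cones, using the bipolar coordinates employed in \cite{AP,AZ}.

\begin{lemma}\label{lem:shells}
For $t,t'\in I_R$ and any $x,x'$, we have $|S^*(t,x)\cap S^*(t',x')|\lesssim R^2/(1+|t-t'|)$.
\end{lemma}

\begin{proof}
Each shell has volume $O(R^2)$, so we may assume that $|t-t'|\ge8$. If the shells meet, then $a=|x-x'|\ge|t-t'|-4\ge|t-t'|/2$. Let $r=|y-x|$ and $r'=|y-x'|$, and let $\theta$ be the angle around the line through $x$ and $x'$. Then $dy=a^{-1}rr'\,dr\,dr'\,d\theta$. On the intersection, $r$ and $r'$ are $O(R)$, and each ranges over an interval of length at most $4$.
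\end{proof}

We next describe the curves along which the energy will flow. In the application, $\dot\gamma$ is the true velocity of the energy, and $W$ is its velocity computed with the flat energy current.

\begin{definition}
Let $\gamma:J\to\R^3$ be $C^1$ on an interval $J$, and let $W:J\to\R^3$ be continuous with $|W|\le1$. The pair $(\gamma,W)$ is \emph{almost causal} if there is $b\ge0$ with $\int_Jb\,dt\le1$ such that
\begin{equation}\label{eq:causal}
1-W(t)\cdot\omega\le2\big(1-\dot\gamma(t)\cdot\omega\big)+b(t)\qquad\text{for all }t\in J,\ \omega\in S^2.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:crossing}
Let $(\gamma,W)$ be almost causal on $J\subset I_R$. Let $J_y=\{t\in J:y\in S(t,\gamma(t))\}$, and let $\tau(y)$ be the measure of $J_y$.
\begin{enumerate}
\item For every $y$ not on the curve, $\int_{J_y}|\xi_{\omega(\gamma(t),y)}|^2_{W(t)}\,dt\le10$.
\item We have $\|\tau^{1/2}\|_{L^{p'}}\lesssim R^{1-\eta}$.
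\end{enumerate}
\end{lemma}

\begin{proof}
Let $w(t)=t-|\gamma(t)-y|$, so that $J_y=\{|w|\le1\}$ and $\dot w=1-\dot\gamma\cdot\omega(\gamma,y)$. By \eqref{eq:seminorm} and \eqref{eq:causal}, the integrand in the first claim is at most $4\dot w+2b$. The claim follows because $\int_{J_y}\dot w\,dt=\int_J\frac d{dt}H(w)\,dt\le2$, with $H$ as in Lemma~\ref{lem:flux}.

By \eqref{eq:causal}, we also have $\dot w\ge-b/2$. Hence $|w|\le2$ between any two points of $J_y$. If $\tau(y)>\ell$, it follows that there are consecutive multiples $t,t'\in J$ of $\ell/2$ with $y\in S^*(t,\gamma(t))\cap S^*(t',\gamma(t'))$. There are $O(R/\ell)$ such pairs, so Lemma~\ref{lem:shells} gives
\[
|\{\tau>\ell\}|\lesssim\frac{R^3}{\ell(1+\ell)}\qquad\text{for all }\ell>0 .
\]
Since $1<p'/2<2$, we obtain $\int\tau^{p'/2}dy\lesssim R^3$. Finally, $3/p'=1-\eta$.
\end{proof}

\section{Estimates for the linear wave equation}\label{sec:linear}

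We prove three kinds of estimates for free waves, and we then transfer them to the inhomogeneous equation in Section~\ref{sec:inhom}. Mixed norms are taken first in space and then in time.

\subsection{Good derivatives along curves}

\begin{proposition}\label{prop:curve}
Let $u$ be a free wave, and let $(\gamma,W)$ be almost causal on $J\subset s+I_R$. Then
\[
\int_J|\p u(t,\gamma(t))|_{W(t)}\,dt\lesssim R^{-\eta}\|\p u(s)\|_{W^{4,p}} .
\]
\end{proposition}

\begin{proof}
We may take $s=0$. We apply Proposition~\ref{prop:pointwise} with the seminorm $|\cdot|_{W(t)}$, integrate in $t$, and use Cauchy--Schwarz on $J_y$. By the first part of Lemma~\ref{lem:crossing}, the left hand side is bounded by a constant times
\[
R^{-1}\int\big(\tau^{1/2}+R^{-1}\tau\big)g\,dy\lesssim R^{-1}\|\tau^{1/2}\|_{L^{p'}}\|g\|_{L^p},
\]
where we used $\tau\le R$. The second part of that Lemma completes the proof.
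\end{proof}

\subsection{Decay of a generic derivative}

We call a free wave $u$ a \emph{unit wave issued at time $s$} if $\|\p u(s)\|_{W^{6,3/2}}\le1$. The next Lemma splits such a wave into pieces that are controlled in both $L^1$ and $L^2$.

\begin{lemma}\label{lem:atoms}
Given $R$, a unit wave issued at time $s$ can be written as a sum of free waves $u=u^\flat+\sum_{M\le R^4}u_M$ with
\[
\|\p u_M(s)\|_{W^{4,1}}\lesssim M,\qquad\|\p u_M\|_{L^\infty H^4}\lesssim M^{-1/2},\qquad\|\p u^\flat\|_{L^\infty H^4}\lesssim R^{-2}.
\]
\end{lemma}

\begin{proof}
We use Lipschitz truncation, as in \cite{AF}. Let $(f_0,f_1)=(1-\Delta)^3(u,\p_tu)(s)$ and $f=(\nabla f_0,f_1)$. The Hardy--Littlewood maximal function $f^*$ of $|f|$ satisfies $\|f^*\|_{L^{3/2}}\lesssim1$. Thus $E_M=\{f^*>M^{-2}\}$ has measure $O(M^3)$.

The standard inequality $|f_0(x)-f_0(y)|\lesssim|x-y|(f^*(x)+f^*(y))$, valid at Lebesgue points, shows that $f_0$ agrees almost everywhere outside $E_M$ with a function $f_0^M$ on $\R^3$ of Lipschitz constant $O(M^{-2})$. Let $f^M=(\nabla f_0^M,f_1\mathbf 1_{E_M^c})$. Then $f^M=f$ almost everywhere outside $E_M$, and $|f^M|\lesssim\min(f^*,M^{-2})$. In particular, $\|f^M\|_{L^2}\lesssim M^{-1/2}$. We write
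\[
f=(f-f^1)+\sum_{2\le M\le R^4}(f^{M/2}-f^M)+f^{R^4}.
\]
The first term is $O(1)$ in $L^1$. The term with index $M$ is supported in $E_M$, so it is $O(M)$ in $L^1$ and $O(M^{-1/2})$ in $L^2$. The operator $(1-\Delta)^{-3}$ preserves gradients, and it maps $L^1$ to $W^{4,1}\cap H^4$ and $L^2$ to $H^4$. Applying it to these terms gives the data for $u_1$, $u_M$, and $u^\flat$.
\end{proof}

\begin{proposition}\label{prop:generic}
Let $u$ be a unit wave issued at time $s$. On $(s+I_R)\times\R^3$, we have
\[
\|\p u\|_{L^\infty L^\infty}\lesssim R^{-1/3},\qquad\|\p u\|_{L^\infty L^3}\lesssim R^{-1/4},\qquad\|\p u\|_{L^2L^\infty}+\|\p u\|_{L^{9/2}L^{9/2}}\lesssim R^{-1/7}.
\]
\end{proposition}

\begin{proof}
Take $s=0$. Proposition~\ref{prop:pointwise} gives $|\p u(t,x)|\lesssim R^{-1}\int_{S(t,x)}g$, and the first bound follows from H\"older's inequality. It also gives $|\p u_M|\lesssim M/R$, so that $\|\p u_M(t)\|_{L^3}\lesssim(M/R)^{1/3}M^{-1/3}=R^{-1/3}$. Summing the $O(\log2R)$ pieces proves the second bound.

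For a measurable function $x(t)$ on $I_R$, consider the operator $\mathcal Ag(t)=R^{-1}\int_{S(t,x(t))}g$. Its norm from $L^1$ to $L^2(I_R)$ is at most $R^{-1/2}$. By Lemma~\ref{lem:shells}, the kernel of $\mathcal{AA}^*$ is $O((1+|t-t'|)^{-1})$, so the norm of $\mathcal A$ from $L^2$ to $L^2(I_R)$ is $O(\log^{1/2}2R)$. By interpolation, its norm from $L^{3/2}$ is $O(R^{-1/6}\log^{1/3}2R)$, uniformly in $x(t)$. This proves the $L^2L^\infty$ bound. Finally,
\[
\iint|\p u|^{9/2}\,dx\,dt\le\|\p u\|_{L^\infty L^3}^3\,R^{1/4}\|\p u\|_{L^2L^\infty}^{3/2}\lesssim R^{-5/7},
\]
and $\frac29\cdot\frac57>\frac17$.
\end{proof}

\subsection{A bilinear estimate}

\begin{proposition}\label{prop:bilinear}
Let $u$ and $v$ be unit waves issued at times $s$ and $s'$. Let $R\le R'$, and let $J=(s+I_R)\cap(s'+I_{R'})$. Then
\[
\|\Q(\p u,\p v)\|_{L^{3/2}(J\times\R^3)}\lesssim R^{-1/3}\min\big(R^{-1/20},\,R(R')^{-1/4}\big).
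\]
\end{proposition}

\begin{proof}
Since $|J|\le R$, the second bound follows from the $L^\infty L^3$ estimates. For the first, we decompose both waves using Lemma~\ref{lem:atoms} with the parameter $R$. The terms containing $u^\flat$ or $v^\flat$ contribute $O(R^{2/3-2})$. There are $O(\log^22R)$ other terms, so it suffices to show that $Z=\Q(\p u_M,\p v_{M'})$ satisfies
\begin{equation}\label{eq:atomgoal}
\|Z\|_{L^{3/2}}^3\lesssim R^{-7/6}.
\end{equation}
All norms in this proof are taken over subsets of $J\times\R^3$.

Let $g=M^{-1}|\nabla^{\le4}\p u_M(s)|$, so that $\|g\|_{L^1}\lesssim1$. The proportion of the fronts of $u_M$ that pass through $(t,x)$ is measured by
\[
\mu(t,x)=\int_{S(t-s,x)}g(y)\,dy\lesssim1 .
\]
We apply Proposition~\ref{prop:pointwise} to $u_M$ with the seminorm $\Q(\,\cdot\,,\p v_{M'}(t,x))$. Lemma~\ref{lem:null} and Cauchy--Schwarz in $y$ then give
\[
Z^2\lesssim\frac{M^2}{R^2}\,\mu\int_{S(t-s,x)}\Big(|\p v_{M'}(t,x)|^2_{\omega(x,y)}+R^{-2}|\p v_{M'}(t,x)|^2\Big)g(y)\,dy .
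\]
We integrate in $(t,x)$ and use Lemma~\ref{lem:flux} for each $y$. For every $\lambda>0$, this yields
\begin{equation}\label{eq:L2a}
\|Z\|_{L^2(\mu\le\lambda)}\lesssim\lambda^{1/2}R^{-1}M(M')^{-1/2},\qquad\|Z\|_{L^2}\lesssim R^{-1}M(M')^{-1/2}.
\end{equation}
Exchanging the two waves and using $R'\ge R$, we also have
\begin{equation}\label{eq:L2b}
\|Z\|_{L^2}\lesssim R^{-1}M'M^{-1/2}.
\end{equation}

We turn to $L^1$ bounds. On the cone $|t-s-|x-y||\le1$, we expand the null form using Lemma~\ref{lem:null} with $W=\omega(x,y)$. We bound the good derivative by Lemma~\ref{lem:flux} and the other factor by its energy. The integral of $Z$ over this cone is then $O(R^{1/2}(MM')^{-1/2})$. Integrating against $g(y)\,dy$ gives the same bound for $\|\mu Z\|_{L^1}$. Together with conservation of energy, this shows that
\begin{equation}\label{eq:L1}
\|Z\|_{L^1}\lesssim R(MM')^{-1/2},\qquad\|Z\|_{L^1(\mu>\lambda)}\lesssim\lambda^{-1}R^{1/2}(MM')^{-1/2}.
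\end{equation}

On each of the sets $\{\mu\le\lambda\}$ and $\{\mu>\lambda\}$, we now use $\|Z\|_{L^{3/2}}^3\le\|Z\|_{L^1}\|Z\|_{L^2}\|Z\|_{L^2}$, and we bound the three factors by \eqref{eq:L1}, \eqref{eq:L2a}, and \eqref{eq:L2b}. The powers of $M$ and $M'$ cancel, leaving
\[
\|Z\|_{L^{3/2}}^3\lesssim\lambda^{1/2}R^{-1}+\lambda^{-1}R^{-3/2}.
\]
The choice $\lambda=R^{-1/3}$ gives \eqref{eq:atomgoal}.
\end{proof}

\subsection{The inhomogeneous equation}\label{sec:inhom}

In this Section, $\Phi$ is any smooth function on $[0,t_*]\times\R^3$, and all time intervals are intersected with $[0,t_*]$. For a cube $K$ of side $T$, we set
\begin{equation}\label{eq:sigma}
\sigma(K)=\|\p\Phi(0)\|_{W^{7,p}(16K)}+\big\|\langle t\rangle^{1/3+\delta}\Box\Phi\big\|_{L^p([0,2T-1);W^{7,p}(16K))}.
\end{equation}

\begin{proposition}\label{prop:inhom}
Let $K$ be a cube of side $T$. On $I_T\times4K$, we have
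\begin{align}
\|\p\Phi\|_{L^\infty L^\infty}&\lesssim T^{-1/3}\sigma(K),\label{eq:a}\\
\|\p\Phi\|_{L^2L^\infty}+\|\p\Phi\|_{L^{9/2}L^{9/2}}&\lesssim T^{-1/7}\sigma(K),\label{eq:b}\\
\|\Q(\p\Phi,\p\Phi)\|_{L^{3/2}L^{3/2}}&\lesssim T^{-1/3-2\delta}\sigma(K)^2.\label{eq:c}
\end{align}
Moreover, if $(\gamma,W)$ is almost causal on a subinterval of $I_T$ and $\gamma$ stays in $4K$, then
\begin{equation}\label{eq:d}
\int|\p\Phi(t,\gamma(t))|_{W(t)}\,dt\lesssim T^{-\eta}\sigma(K).
\end{equation}
\end{proposition}

\begin{proof}
We normalize $\sigma(K)=1$ and subtract from $\Phi$ the mean of $\Phi(0)$ over $16K$. We then multiply the data and the source by a cutoff at scale $T$ which equals $1$ on $8K$ and is supported in $16K$. By finite speed of propagation, $\p\Phi$ is unchanged on $I_T\times4K$. By Poincar\'e's inequality, the norms in \eqref{eq:sigma}, now taken over $\R^3$, are $O(1)$.

Duhamel's formula gives, for $t\in I_T$,
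\[
\p\Phi(t)=\sum_{R\le T}U_R(t),\qquad U_R(t)=\int_{t-s\in I_R}\p u_s(t)\,d\nu(s).
\]
Here $u_s$ is a free wave with $\|\p u_s(s)\|_{W^{7,p}}\le1$. By Sobolev embedding, it is a bounded multiple of a unit wave issued at time $s$. The measure $\nu$ on $[0,2T-1)$ consists of an atom of mass $O(1)$ at $0$ and the density $\|\Box\Phi(s)\|_{W^{7,p}}$. Its total mass is $O(1)$ by H\"older's inequality, since $p'>3$.

Let $\kappa_R=T^{-\delta}$ if $R\le T/4$, and let $\kappa_R=1$ otherwise. We divide $I_T$ into intervals $J$ of length $R$, and we claim that
\begin{equation}\label{eq:nu}
\Big(\sum_J\nu(J-I_R)^{3/2}\Big)^{2/3}\lesssim(R/T)^{1/3}\kappa_R,\qquad\nu(I_T-I_R)\lesssim\kappa_R .
\end{equation}
This is clear if $R>T/4$. Otherwise, the intervals $J-I_R$ have length $2R$, have bounded overlap, and lie in $\{s\ge T/2\}$. H\"older's inequality then bounds the $\ell^p$ norm of their masses by $CR^{1/p'}T^{-1/3-\delta}$. This gives the first estimate in \eqref{eq:nu}, and the second follows from the first.

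We apply Minkowski's inequality and Proposition~\ref{prop:generic} on each $J$, and we sum using \eqref{eq:nu}. The function $U_R$ contributes $O(T^{-1/3}\kappa_R)$ to \eqref{eq:a} and $O(R^{-1/7}(R/T)^{1/3})$ to \eqref{eq:b}. By Proposition~\ref{prop:curve}, it contributes $O(R^{-\eta}\kappa_R)$ to \eqref{eq:d}. Summing over $R$ proves these three estimates, since $\eta<\delta$.

In the same way, Proposition~\ref{prop:bilinear} and \eqref{eq:nu} give, for $R\le R'$,
\[
\|\Q(U_R,U_{R'})\|_{L^{3/2}(I_T\times\R^3)}\lesssim T^{-1/3}\min\big(R^{-1/20},R(R')^{-1/4}\big)\kappa_R\kappa_{R'} .
\]
The sum of the minimum over $R$ is $O((R')^{-1/84})$, and $\kappa_R\le\kappa_{R'}$. The total is therefore bounded by $CT^{-1/3}(T^{-2\delta}+T^{-1/84})$. As $2\delta<1/84$, this proves \eqref{eq:c}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We use the standard local theory for symmetric quasilinear systems (see \cite{HKM} and \cite[Chapter 6]{Ho}). Smooth compactly supported data with $|\p\phi|$ small have a unique smooth local solution. It can be continued for as long as $|\p\phi|$ remains small and $|\p^2\phi|$ remains bounded. Uniqueness holds locally, with speed of propagation at most $2$.

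We first reduce to compactly supported data. Let $K_0$ be a large cube of side $L$, and let $c$ be the mean of $\phi_0$ over $K_0$. By Poincar\'e's inequality and \eqref{eq:data}, the means of $\phi_0$ over nested cubes of sides $\rho$ and $2\rho$ differ by $O(\epsilon/\rho)$. Summing along a chain of cubes gives $\|\phi_0-c\|_{L^p(K)}\lesssim\epsilon\rho^{1+\eta}$ for all cubes $K\subset K_0$ of side $\rho$. Let $\chi$ be a cutoff at scale $L$ which is supported in $K_0$ and equals $1$ on $\frac12K_0$. Then $(\chi(\phi_0-c),\chi\phi_1)$ satisfies \eqref{eq:data} with $C\epsilon$ in place of $\epsilon$. The equation is invariant under adding constants, so the general case follows by local uniqueness on letting $K_0$ exhaust $\R^3$.

\subsection{Bootstrap assumption}

Let $\Phi$, $\Psi$, and $F$ be as in \eqref{eq:PhiPsi}. Suppose that the solution exists on $[0,t_*]$, and intersect all time intervals with this one. We assume that, for every $\rho$ and every cube $K$ of side $\rho$,
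\begin{equation}\label{eq:boot}
\big\|\langle t\rangle^{1/3+\delta}F\big\|_{L^p([0,2\rho-1);W^{k+8,p}(K))}\le\epsilon\rho^\eta .
\end{equation}
The left hand side vanishes when $t_*=0$. It is continuous in $t_*$, uniformly in $K$, because $F$ is smooth and compactly supported in space.

By \eqref{eq:data} and \eqref{eq:boot}, every cube of side $T$ satisfies
\begin{equation}\label{eq:sigmabound}
\sigma(K)\lesssim\epsilon T^\eta .
\end{equation}
Thus \eqref{eq:a} gives \eqref{eq:decay} on $[0,t_*]$. In particular, $|\p\Phi|\lesssim\epsilon$, so Lemma~\ref{lem:commuted} applies, and
\[
|F|\lesssim|\p\Phi|^2,\qquad|\p^2\phi|\lesssim|\p\Phi|.
\]
In view of the continuation criterion, it now suffices to prove \eqref{eq:energy} and to recover \eqref{eq:boot} with $\epsilon/2$ in place of $\epsilon$.

\subsection{The energy estimate}

Fix a constant $\varrho>0$, whose only purpose is to keep the energy density positive. No constant below depends on it. With $g^{\alpha\beta}=m^{\alpha\beta}-h^{\alpha\beta}$, we define the current
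\[
\J^\alpha=\langle g^{\alpha\beta}\p_\beta\Psi,\p_t\Psi\rangle-\tfrac12\delta^\alpha_0\langle g^{\mu\nu}\p_\mu\Psi,\p_\nu\Psi\rangle+\varrho\,\delta_0^\alpha,
\]
where $\langle\cdot,\cdot\rangle$ is the Euclidean inner product on components. We also set
\[
e=\tfrac12|\p\Psi|^2+\varrho,\qquad W=-\frac{\langle\p_t\Psi,\nabla\Psi\rangle}{e},\qquad V^i=\frac{\J^i}{\J^0},\qquad\Lambda=|\p\Phi|_W+|\p\Phi|^2 .
\]
Then $|W|\le1$, and $\J=e(1,W)+O(e|\p\phi|)$. In particular, $V$ is smooth and $|V|\le2$. For every $W'$ in the closed unit ball, the definition of $W$ gives
\begin{equation}\label{eq:selfgood}
|\p\Psi|_{W'}^2=|\p\Psi|^2-2e\,W\cdot W'\le2e(1-W\cdot W').
\end{equation}

The following Lemma shows that $\Lambda$ controls both the growth of the energy and the failure of its flow lines to be causal.

\begin{lemma}\label{lem:current}
There is a constant $C_1$ such that
\[
|\p_\alpha\J^\alpha|\le C_1\Lambda\J^0,\qquad\text{and}\qquad1-W\cdot\omega\le2(1-V\cdot\omega)+C_1\Lambda\quad\text{for all }\omega\in S^2 .
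\]
\end{lemma}

\begin{proof}
By \eqref{eq:selfgood} with $W'=W$ and by \eqref{eq:seminorm}, we have $|\p\Phi||\p\Psi|_W\le2e^{1/2}|\p\Phi|_W$. Lemma~\ref{lem:null} therefore gives
\begin{equation}\label{eq:Qtop}
\Q(\p\Phi,\p\Psi)+|\p\Phi|^2|\p\Psi|\lesssim\Lambda e^{1/2}.
\end{equation}
Using the symmetry of $h$, we compute
\[
\p_\alpha\J^\alpha=\langle g^{\alpha\beta}\p_\alpha\p_\beta\Psi,\p_t\Psi\rangle-\langle(\p_\alpha h^{\alpha\beta})\p_\beta\Psi,\p_t\Psi\rangle+\tfrac12\langle(\p_th^{\mu\nu})\p_\mu\Psi,\p_\nu\Psi\rangle .
\]
The first term is $O(\Lambda e)$ by \eqref{eq:top} and \eqref{eq:Qtop}. In the other two, we may replace $h$ by its linear part, with an error $O(|\p\Phi|^2e)$. We suppress component indices on $G$ and $\phi$, and we let $\psi,\tilde\psi$ denote components of $\Psi$. The second term is then a sum of terms $[G^{\alpha\beta\gamma}\p_\alpha\p_\gamma\phi\,\p_\beta\psi]\,\p_t\tilde\psi$. The third is a sum of terms
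\[
G^{\mu\nu\gamma}\p_t\p_\gamma\phi\,\p_\mu\psi\,\p_\nu\tilde\psi=\big[G^{\mu\nu\gamma}\p_\mu\p_\gamma\phi\,\p_\nu\tilde\psi\big]\p_t\psi+G^{\mu\nu\gamma}\big[\p_t\p_\gamma\phi\,\p_\mu\psi-\p_\mu\p_\gamma\phi\,\p_t\psi\big]\p_\nu\tilde\psi .
\]
The second part of Lemma~\ref{lem:null} applies to each square bracket, and bounds it by $C\Q(\p\Phi,\p\Psi)+C|F||\p\Psi|$. This is $O(\Lambda e^{1/2})$ by \eqref{eq:Qtop}, which proves the first claim.

For the second claim, let $\xi=\xi_\omega$ and $z=1-W\cdot\omega\in[0,2]$. By \eqref{eq:seminorm} and \eqref{eq:selfgood}, we have $\p\Psi=\xi\,\p_t\Psi+O((ez)^{1/2})$. Inserting this into the terms of $\J$ that contain $h$, we find
\[
\J^0(1-V\cdot\omega)=\J^\alpha\xi_\alpha=ez+O\big(e|h^{\alpha\beta}\xi_\alpha\xi_\beta|+e|\p\phi|z^{1/2}\big).
\]
The null condition and the inequality $|W-\omega|^2\le2z$ give
\[
|h^{\alpha\beta}\xi_\alpha\xi_\beta|\lesssim|\p\phi|_\omega+|\p\phi|^2\le|\p\phi|_W+|W-\omega||\p\phi|+|\p\phi|^2\lesssim\Lambda+|\p\phi|z^{1/2}.
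\]
Dividing by $\J^0=e(1+O(|\p\phi|))$, we conclude that
\[
1-V\cdot\omega=z+O(\Lambda+|\p\phi|z^{1/2})\ge z/2-C\Lambda .\qedhere
\]
\end{proof}

Now let $\gamma$ be a flow line, $\dot\gamma=V(t,\gamma)$, and fix $T$. For $t\in I_T$, the curve stays in $4K$ for some cube $K$ of side $T$. Let $J$ be any initial segment of $I_T$ with $C_1\int_J\Lambda(t,\gamma(t))\,dt\le1$. By Lemma~\ref{lem:current}, the pair consisting of $\gamma(t)$ and $W(t,\gamma(t))$ is almost causal on $J$. Hence \eqref{eq:d}, \eqref{eq:b}, and \eqref{eq:sigmabound} give
\[
\int_J\Lambda(t,\gamma(t))\,dt\lesssim T^{-\eta}\sigma(K)+T^{-2/7}\sigma(K)^2\lesssim\epsilon .
\]
For $\epsilon$ small, continuity shows that this holds with $J=I_T$. Summing over $T$, we find that every flow line satisfies
\[
\int_0^t\Lambda(s,\gamma(s))\,ds\lesssim\epsilon\log(2+t).
\]

Let $X_t$ be the flow of $V$. It is a diffeomorphism of $\R^3$ which moves points by at most $2t$, and
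\[
\frac d{dt}\big(\J^0(t,X_t)\det\nabla X_t\big)=(\p_\alpha\J^\alpha)(t,X_t)\det\nabla X_t .
\]
We apply Lemma~\ref{lem:current} and Gr\"onwall's inequality along each flow line, and then change variables. For bounded $E$, this gives
\[
\int_E\J^0(t,x)\,dx\le(2+t)^{C\epsilon}\int_{E_{2t}}\J^0(0,x)\,dx .
\]
Letting $\varrho\to0$ proves \eqref{eq:energy} for bounded $E$, and hence for all $E$.

\subsection{Recovery of the bootstrap assumption}

Let $K_0$ be a cube of side $\rho$, and let $T\le\rho$. We divide $K_0$ into cubes $K$ of side $T$. The cubes $16K$ have bounded overlap and lie in $16K_0$, so \eqref{eq:data} and \eqref{eq:boot} give
\begin{equation}\label{eq:sum}
\sum_K\Big(\sigma(K)^p+\|\p\phi(0)\|^p_{W^{N+1,p}(16K)}\Big)\lesssim(\epsilon\rho^\eta)^p .
\end{equation}

We first estimate $k$ derivatives of $F$. Passing from $L^{3/2}$ to $L^p$ on $I_T\times K$ costs a factor $T^{4\eta/3}$. Thus \eqref{eq:Flow}, \eqref{eq:b}, \eqref{eq:c}, and \eqref{eq:sigmabound} give
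\[
\|F\|_{L^p(I_T;W^{k,p}(K))}\lesssim T^{4\eta/3}\big(T^{-1/3-2\delta}\sigma(K)^2+T^{-3/7}\sigma(K)^3\big)\lesssim\epsilon T^{-1/3-2\delta+4\eta}\sigma(K).
\]
For $N-1$ derivatives, we use \eqref{eq:Fhigh}, H\"older's inequality, and \eqref{eq:energy} to obtain
\[
\|F\|_{L^p(I_T;W^{N-1,p}(K))}\lesssim\epsilon T^{4/p-3/2+C\epsilon}\|\p\phi(0)\|_{H^N(16K)}\lesssim\epsilon T^2\|\p\phi(0)\|_{W^{N+1,p}(16K)} .
\]
The last step uses Sobolev embedding on unit cubes and $\ell^p\subset\ell^2$. Summing over $K$ with \eqref{eq:sum} and recalling that $\eta=\delta/10$, we get
\[
\|F\|_{L^p(I_T;W^{k,p}(K_0))}\lesssim\epsilon^2\rho^\eta T^{-1/3-8\delta/5},\qquad\|F\|_{L^p(I_T;W^{2k-1,p}(K_0))}\lesssim\epsilon^2\rho^\eta T^2 .
\]

Let $\theta=8/(k-1)$. The inequality $\|f\|_{W^{k+8,p}}\lesssim\|f\|_{W^{k,p}}^{1-\theta}\|f\|_{W^{2k-1,p}}^\theta$ holds on unit cubes, and hence on $K_0$ with the same constant. Our choice of $k$ ensures that $3\theta\le\delta/10$, so
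\[
\|F\|_{L^p(I_T;W^{k+8,p}(K_0))}\lesssim\epsilon^2\rho^\eta T^{-1/3-3\delta/2}.
\]
We multiply by $T^{1/3+\delta}$ and sum over $T\le\rho$. This bounds the left hand side of \eqref{eq:boot} by $C\epsilon^2\rho^\eta$, which is at most $\frac12\epsilon\rho^\eta$ when $\epsilon_0$ is small. Theorem~\ref{thm:main} follows. \qed

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

We choose $\phi$ so that it focuses along an entire null segment. This amplifies a high frequency packet in $\psi$, which then forces $\zeta$ to blow up. Throughout, $T\to\infty$ while the other parameters are fixed.

\subsection{The focusing wave}

Let $e_1=(1,0,0)$, and let $\chi\ge0$ be a nonzero smooth function supported in the ball of radius $1/10$ around $e_1$. The backward cone from $(t,te_1)$ meets the initial slice in the level set $\vartheta=t$ of the function $\vartheta(y)=|y|^2/(2y_1)$. For a constant $A$ to be chosen, let $\phi$ be the free wave with data
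\[
\phi_0=0,\qquad\phi_1(y)=AT^{-2}\log T\ \chi(y/T)\sin\vartheta(y).
\]
On the support of $\phi_1$, we have $0<\vartheta<T$ and $\p_1\vartheta\ge1/3$, and the derivatives of $\vartheta$ are bounded uniformly in $T$. Thus $\|\phi_1\|_{W^{n,q}}\lesssim AT^{3/q-2}\log T$, which tends to zero because $q>3/2$. Kirchhoff's formula gives
\begin{equation}\label{eq:phibound}
|\p^a\phi|\le C_aAT^{-1}\log T\qquad\text{for }0\le t\le2T .
\end{equation}

Let $L=\p_t+\p_1$, and define $\Theta$ by $L\Theta=\cos(t)L\phi$ and $\Theta|_{t=0}=0$. The function $\phi(t,te_1)$ vanishes at $t=0$ and $t=T$. The fundamental solution is $(2\pi)^{-1}$ times the Dirac mass in $t^2-|x|^2$, and $t^2-|te_1-y|^2=2y_1(t-\vartheta(y))$. Integrating by parts, we obtain
\[
\Theta(T,Te_1)=\int_0^T\sin(t)\,\phi(t,te_1)\,dt=\frac1{4\pi}\int\frac{\sin\vartheta(y)}{y_1}\,\phi_1(y)\,dy\ge c_0A\log T
\]
for large $T$, where $c_0>0$ depends only on $\chi$. We now fix $A=(2n+3)/c_0$. By \eqref{eq:phibound}, $\Theta$ and each of its derivatives are $O(\log T)$ for $0\le t\le2T$.

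\subsection{Amplification and blow up}

Let $\mathcal P=\Box-2\cos(t)\,Q_0(\p\phi,\p\,\cdot\,)$ and $\lambda=T^2$. For any function $a$,
\[
\mathcal P\big(e^{i\lambda(t-x_1)+\Theta}a\big)=e^{i\lambda(t-x_1)+\Theta}\big(2i\lambda La+e^{-\Theta}\mathcal P(e^\Theta a)\big).
\]
Let $a_0=\chi_0(x-te_1)$, where $\chi_0$ is a cutoff equal to $1$ on the unit ball. Define $a_{j+1}$ by $2iLa_{j+1}=-e^{-\Theta}\mathcal P(e^\Theta a_j)$ with $a_{j+1}|_{t=0}=0$. These functions are supported in a fixed tube around the ray $x=te_1$. By induction, each derivative of $a_j$ is bounded on $[0,2T]$ by $T^j$ times a power of $\log T$. We set
\[
\tilde\psi=\lambda^{-n-2}e^{i\lambda(t-x_1)+\Theta}\sum_{j=0}^\ell\lambda^{-j}a_j,
\]
and we let $\psi$ solve $\mathcal P\psi=0$ with the same data as $\tilde\psi$. These data are compactly supported, and they tend to zero in $W^{n,q}$.

The sum telescopes, so $\mathcal P\tilde\psi=\lambda^{-n-2-\ell}e^{i\lambda(t-x_1)}\mathcal P(e^\Theta a_\ell)$. This is $O(T^{C-\ell})$ in $L^1L^2$ on $[0,2T]$, with an exponent $C$ independent of $\ell$. By \eqref{eq:phibound}, the energy estimate for $\mathcal P$ on this interval also loses only a fixed power of $T$. Choosing $\ell$ large, we therefore have $\|\p(\psi-\tilde\psi)\|_{L^\infty L^2}\le1$ on $[0,2T]$ for large $T$.

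Within distance $1/\log T$ of the point $(T,Te_1)$, we have $|\p_t\tilde\psi|\gtrsim\lambda^{-n-1}T^{c_0A}=T$. It follows that the integral of $|\p\psi|^4$ over the unit spacetime ball around this point tends to infinity with $T$.

Finally, take zero data for $\zeta$, and suppose that \eqref{eq:counter} has a global smooth solution. Its first two components are $\phi$ and $\psi$, by uniqueness for linear equations. Let $\beta\ge0$ be a translate of a fixed cutoff, equal to $1$ on the ball just described. Multiplying the equation for $\zeta$ by $\beta^4$ and integrating by parts gives
\[
\iint\big(|\p\zeta|^4+|\p\psi|^4\big)\beta^4\,dx\,dt\le4\iint|\p\zeta|\,\beta^3|\p\beta|\,dx\,dt\le\iint|\p\zeta|^4\beta^4\,dx\,dt+C,
\]
with $C$ independent of $T$. This is a contradiction when $T$ is large. \qed

\end{document}
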